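# Dynamic Hypergraph Maximal Matching in $O(r\log\log n)$ Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maximal matching in a hypergraph of rank $r$ that undergoes edge insertions and deletions and has at most $n$ edges at any time. The fastest published algorithm has amortized update time $O(r^2)$ [AS, ESA'21], whereas reading an update takes $O(r)$ time. The same quadratic bound is the best one published for dynamic set cover with approximation ratio exactly $f$, the maximum frequency. It was overcome in [BSZ, SODA'25] for ratio $(1+\epsilon)f$, by a method that does not yield a matching.

We obtain the following results against an oblivious adversary.

- A maximal matching can be maintained in $O(r\log\log n)$ expected amortized update time, with $O(1)$ expected amortized changes to the matching.
- An $f$-approximate unweighted set cover can be maintained in $O(f\log\log n)$ expected amortized update time.

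For explicitly specified updates, both time bounds are optimal up to the factor $\log\log n$.

## 1 Introduction

A hypergraph has *rank* $r$ if every edge contains at most $r$ vertices. Two edges *meet* if they share a vertex. A *matching* is a collection of pairwise disjoint edges, and it is *maximal* if every edge meets one of its members. In the dynamic problem, edges are inserted and deleted one at a time, and a maximal matching must be maintained throughout. We write $n\ge4$ for an upper bound on the number of edges present at any time.

The problem is closely tied to set cover. View every set as a vertex, and every element as the edge formed by the sets that contain it. The rank is then the frequency $f$. The vertices of a maximal matching $M$ form a cover of size at most $f|M|$, and every cover has size at least $|M|$. A maximal matching therefore gives an $f$-approximation. For fixed $f$, this ratio is best possible under the unique games conjecture [KR08].

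For graphs, Baswana, Gupta and Sen [BGS11] obtained logarithmic amortized update time, and Solomon [Sol16] obtained constant time. Assadi and Solomon [AS21] gave algorithms for hypergraphs with update times $O(r^3)$ and $O(r^2)$. They identified ratio $f$ in time $O(f)$ as the ultimate target for set cover. Later parallel algorithms use $\mathrm{poly}(r\log n)$ [GT24] and $O(r^3)$ [BB25] work per update. All these algorithms are randomized and assume an oblivious adversary. Blelloch and Brady [BB25] express doubts about the proof of the $O(r^2)$ bound; nothing below depends on that bound.

More is known if a factor $1+\epsilon$ may be lost. Following [AAG+19, BHN19, BHNW21], Bukov, Solomon and Zhang [BSZ25] maintain a $(1+\epsilon)f$-approximate unweighted cover in $O_\epsilon(f\log^*f)$ time. Their algorithm uses the slack $\epsilon$ to postpone the effect of deletions, and its dual solution is fractional. A maximal matching allows neither relaxation.

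**Question 1.1.** *Can a maximal matching in a rank-$r$ hypergraph be maintained in time close to the $O(r)$ needed to read an update? In particular, can set cover be maintained with ratio exactly $f$ in time close to $O(f)$?*

### 1.1 Our result

We answer Question 1.1 with an overhead of $\log\log n$. Table 1 compares the result with earlier work.

**Theorem 1.1.** *There is a randomized algorithm that maintains a maximal matching in an initially empty hypergraph of rank $r$ under edge insertions and deletions. Against an oblivious adversary, its expected amortized update time is $O(r\log\log n)$, and the expected amortized number of changes to the matching is $O(1)$.*

**Corollary 1.1.** *An $f$-approximate unweighted set cover can be maintained under element updates, against an oblivious adversary, in $O(f\log\log n)$ expected amortized time, where $n$ bounds the number of elements.*

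**Remark.** The matching is maximal for every outcome of the random choices. We use a word RAM with $\Omega(\log n)$-bit words and an initially empty table indexed by the vertices. Our bound is $o(r^2)$ whenever $r=\omega(\log\log n)$. For example, at $r=\Theta(\log n)$ it replaces $O(\log^2n)$ by $O(\log n\log\log n)$. It does not improve on $O(r^2)$ when $r=O(\log\log n)$, and we leave open whether $O(r)$ is achievable.

| reference | maximal matching? | cover ratio ($f=r$) | update time | adversary |
|---|---|---|---|---|
| [BHN19] | no | $(1+\epsilon)f$ | $O_\epsilon(r\log n)$ | deterministic |
| [BHNW21] | no | $(1+\epsilon)f$ | $O_\epsilon(r^2)$ | deterministic |
| [BSZ25] | no | $(1+\epsilon)f$ | $O_\epsilon(r\log^*r)$ | adaptive |
| [AS21] | yes | $f$ | $O(r^2)$ | oblivious |
| [BB25] | yes | $f$ | $O(r^3)$ | oblivious |
| **new** | yes | $f$ | $O(r\log\log n)$ | oblivious |

Table 1: Amortized bounds for unweighted instances. The first three algorithms also handle weights.

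### 1.2 Technical and conceptual contribution

An unmatched edge needs a matched edge that meets it as a witness. Finding a new witness takes $O(r)$ time, so our task is to bound the number of such searches.

**Leveling schemes.** The algorithms of [BGS11, Sol16, AS21, BB25] draw each matched edge from a large sample. A new matched edge can displace $r$ old ones, so resampling is done only when the new sample is much larger than the old ones. In the meantime, a matched edge can become the witness of $\mathrm{poly}(r)$ times more edges than its sample pays for.

**Random greedy.** The greedy matching for a random order changes by at most one edge per update in expectation [CHK16]. Behnezhad et al. [BDH+19] show that a vertex update changes the first selected neighbor of $O(\log n)$ vertices, in expectation, in the random greedy independent set. Applied to the line graph, this gives $O(\log n)$ searches per update, and hence time $O(r\log n)$ apart from priority queue operations. Theorem 1.1 reduces the overhead in this implicit bound exponentially.

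**Passive elements and sampling.** Our starting point is the idea behind [BSZ25]. There an element may remain *passive*, holding outdated information that is rarely refreshed, and an expensive test is run on a small random sample. We also keep edges passive and run the expensive test on a sample. What we sample is the passive edges themselves, and the test asks whether too many of them depend on too few matched edges.

#### 1.2.1 Our approach

**Two parts.** The matching consists of a small number of *anchors*, together with a random greedy matching of the *active* edges, which are those that meet no anchor. The anchors keep the degree of the active edges polylogarithmic. A degree-sensitive version of the bound of [BDH+19] then gives $O(\log\log n)$ searches per change to the active edges.

**Balanced loads imply few searches.** A passive edge records all anchors that it meets, and searches again only when all of them are gone. Suppose that at every moment the passive edges can be assigned to anchors with bounded load. We show by a harmonic charging argument that the number of searches is then within a factor $O(\log\log n)$ of the total capacity of the anchors (Lemma 4.4). The assignments at different moments need not be related.

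**Balancing a sample.** Maintaining an assignment, and evicting anchors when it cannot be maintained, has polylogarithmic overhead. We therefore do it only for a $1/\log^2n$ fraction of the passive edges. The sample affects the rest of the algorithm only through the evictions. The list of evictions has a short description, so the sample remains representative (Lemma 4.2).

**Few activations.** An edge could still alternate many times between being active and being covered. To prevent this, each activation gives the edge a small chance of becoming an anchor. An edge that wins blocks all the shorter-lived anchors that could have covered it later, unless it is evicted first. As evictions are rare, there are only $O(1)$ activations per update (Lemma 4.3).

## 2 Preliminaries

We use the following form of the union bound twice. It is the standard inequality behind description-length arguments in learning theory, such as [BEHW87].

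**Lemma 2.1.** *Let $(X_i)$ be a countable family of random variables with $\mathbb E e^{X_i}\le1$, and let $\nu_i>0$ be constants. For every random index $\iota$, which may depend on the $X_i$,*
$$\mathbb E\big[X_\iota-\ln(1/\nu_\iota)\big]\le\ln\sum_i\nu_i .$$

*Proof.* By Jensen's inequality, the left side is at most $\ln\mathbb E[\nu_\iota e^{X_\iota}]\le\ln\sum_i\nu_i\,\mathbb Ee^{X_i}$. ∎

We also use the following result of Pătraşcu and Thorup [PT14]. With word size $w$, a set of $k$ integers can be maintained under insertions, deletions and successor queries in $O(1+\log k/\log w)$ time per operation.

### 2.1 Phases and parameters

The algorithm works in phases. Suppose a phase begins with $m_0$ edges, and let $N=2^L$ be the smallest power of two that is at least $\max\{4m_0,16\}$. We insert the $m_0$ edges into an empty structure, process the next $N/4$ updates, and then delete all remaining edges.

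A phase is thus a sequence of at most $N$ *steps*, numbered from $1$, that does not depend on our random choices. A reinserted edge counts as a new edge. Every edge $x$ has a deletion step $\mathrm{del}(x)$, which is used only in the analysis. If the input ends inside a phase, the final deletions are appended for the analysis.

Fix a phase, and set
$$K=L^3,\quad \Delta=K^2,\quad \mu=L^{-2},\quad H=400L,\quad \lambda=1+\ln(L+1),\quad \Lambda=3+\lceil6\lambda\rceil .$$

We describe the algorithm with uniform random reals, which are only compared with each other and with fixed thresholds. Keeping $O(L)$ bits of each, and breaking ties by index, changes the execution with probability at most $N^{-c}$, for any desired constant $c$. A phase always takes at most $rN^{O(1)}$ time, so the expected bounds are unaffected.

### 2.2 Basic data structures

Between steps, each edge is in one of four states.

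- **Anchor.** Anchors are pairwise disjoint, and each vertex points to the anchor that contains it, if any. An anchor $a$ receives a fixed *size* $s(a)\ge1$ when it is created. An edge that becomes an anchor again counts as a new anchor. For a set $U$ of anchors, $s(U)=\sum_{a\in U}s(a)$.
- **Active.** The edge meets no anchor. Each vertex stores a list of its active edges.
- **Parked.** The edge was active until an anchor meeting it was created. It is kept in a list of that anchor and is ignored until the anchor is removed, like the temporarily deleted edges of [AS21].
- **Passive.** The edge stores a *snapshot*, the set of anchors that it met when it was last scanned. It also stores a positive counter of how many of them remain. Each anchor lists the snapshots that contain it.

All lists are doubly linked with cross pointers. Some passive edges are *monitors*. A monitor may be *assigned* to any anchor that it meets, whether or not that anchor is in its snapshot. The *load* $\ell(a)$ is the number of monitors assigned to $a$, divided by $s(a)$.

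### 2.3 Maximality guarantee

**Invariant 2.1.** *The following hold at the end of every step.*

1. *The anchors are pairwise disjoint, and an edge is active if and only if it meets no anchor.*
2. *Each vertex lies in at most $\Delta$ active edges.*
3. *A maximal matching $M_{\rm gr}$ of the active edges is stored.*

The output consists of the anchors and $M_{\rm gr}$. By (1) and (3), it is a maximal matching.

## 3 Algorithm description

Each step executes Algorithm 1. The list $Q$ holds the edges waiting to be scanned, and is empty between steps.

> **Algorithm 1: one step**
> 1. Call $\mathsf{Balance}$.
> 2. Apply the insertion or deletion.
> 3. Call $\mathsf{Scan}(x)$ for every $x\in Q$, and empty $Q$.
> 4. Hold the lottery, and then enforce the degree bound.
> 5. Update $M_{\rm gr}$.

Anchors are removed only in lines 1 and 2, and are created only in line 4.

### 3.1 Deletion and insertion

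An anchor is removed either because its edge is deleted or because $\mathsf{Balance}$ *evicts* it. In both cases, its parked edges are moved to $Q$ and its monitors become unassigned. The counters of all snapshots that contain it are decremented, and every passive edge whose counter reaches zero is added to $Q$. After an eviction, the edge of the anchor is also added to $Q$.

To delete an edge, we first remove it as an anchor if it is one, and then take it out of all lists. To insert an edge, we add it to $Q$.

### 3.2 Scanning

$\mathsf{Scan}(x)$ finds all anchors that meet $x$, in $O(r)$ time. If there is one, the scan *succeeds*, and $x$ becomes or stays passive with these anchors as its snapshot. Otherwise $x$ becomes active. We call the latter event an *activation*.

A *spell* is a maximal period during which an edge is passive. It starts with a successful scan, and ends with an activation or a deletion. Number its successful scans $0,1,2,\dots$, and cut the spell into *blocks* at scans $\Lambda,2\Lambda,\dots$. Every block other than the last block of its spell is called *complete*.

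For each edge $x$ and each $k$, an independent coin with success probability $\mu$ decides whether the $k$-th block of $x$ is *monitored*. The coin is tossed when the block starts. On success, $x$ becomes a new unassigned monitor. It stays a monitor until the block ends or $\mathsf{Balance}$ dismisses it.

### 3.3 Promoting

**High-level idea.** Every newly active edge gets a chance to become an anchor. The chance decreases slowly with the number of earlier activations of the edge, and the size of a winner increases in inverse proportion.

#### 3.3.1 Description of the $\mathsf{Promote}$ subroutine

For an active edge $x$, the call $\mathsf{Promote}(x,b)$ makes $x$ an anchor and parks at $x$ all other active edges that meet it. If $k$ edges are parked, it sets
$$s(x)=b+k/K .$$
This takes $O(r(k+1))$ time. Line 4 uses the subroutine in two ways.

**The lottery.** The $i$-th activation of $x$ has *class* $j$ if $16^j\le i<16^{j+1}$. It draws an independent uniform *ticket* $\pi(x,i)\in[0,1]$, and has threshold
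$$p_j=4^{-j}/K .$$
Consider the activations of the current step whose tickets are below their thresholds, in increasing order of ticket. If the edge $x$ of such an activation is still active at its turn, call $\mathsf{Promote}(x,4^j)$.

**The degree bound.** While some vertex lies in more than $\Delta$ active edges, call $\mathsf{Promote}(x,1)$ on the first edge $x$ in its list. Only vertices of newly activated edges need to be checked.

#### 3.3.2 Key properties

Line 3 scans every edge that may have lost its last anchor. A promotion uses an active edge and parks all its active neighbors. Hence Invariant 2.1(1) and (2) hold after line 4.

An edge is activated at most once per step, so $4^j\le\sqrt N$ and $s(a)\le N$. The anchors present at any time therefore have total size at most $N^2$.

### 3.4 Balancing

**High-level idea.** We keep all loads at most $H$. Starting from an overloaded anchor, we use the familiar ball-growing technique. Either many monitors can move to anchors with smaller loads, or we find a set of anchors on which many monitors depend entirely. In the latter case we evict that set.

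#### 3.4.1 Description of the $\mathsf{Balance}$ subroutine

While there is an unassigned monitor $x$, $\mathsf{Balance}$ does the following. If $x$ meets no anchor, it is *dismissed* and stops being a monitor. Otherwise, $x$ is assigned to any anchor $a$ that it meets, and $\mathsf{Relieve}(a)$ is called repeatedly until $a$ is evicted or $\ell(a)\le H$.

> **Algorithm 2: $\mathsf{Relieve}(a)$**
>
> Set $U_0=\{a\}$. For $i=0,1,2,\dots$, put $\eta_i=H-4i$ and perform the following round.
> 1. For each $u\in U_i$, examine the monitors assigned to $u$ one at a time. If a monitor meets an anchor of load less than $\eta_i-4$, move it to that anchor. As soon as $\ell(u)<\eta_i-1$, declare $u$ *drained* and go to the next anchor.
> 2. If the drained anchors have total size at least $s(U_i)/2$, return.
> 3. Let $X$ be the set of monitors assigned to the undrained anchors of $U_i$. Let $U_{i+1}$ be the set of all anchors that meet a member of $X$.
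> 4. If $s(U_{i+1})\le2s(U_i)$, evict all anchors in $U_{i+1}$, dismiss all monitors in $X$, and return.

#### 3.4.2 Key properties

Let $S$ be the total size of all anchors created in the phase, and let $S_{\rm ev}$ be the total size of the evicted ones. Let $B_{\rm mon}$ be the number of monitored blocks, and let $J$ be the number of monitored blocks that are last in their spells.

**Lemma 3.1.** *The following hold in every execution.*

1. *After $\mathsf{Balance}$, every monitor is assigned and every load is at most $H$.*
2. *A monitor is dismissed only in the last block of its spell.*
3. *$S_{\rm ev}\le 8J/H$.*
4. *Apart from the removal of anchors, the total time of $\mathsf{Balance}$ is $O(N+rH^2(B_{\rm mon}+HS))$.*

*Proof.* A monitor contributes at most $1$ to a load. Thus loads never exceed $H+1$, and a move never raises a load above $H$. This gives (1), once termination is established by (4).

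A dismissed monitor meets no anchor, so it is in $Q$. No anchor is created before line 3. The edge is therefore deleted or activated in the current step, which proves (2).

We claim that all anchors in $U_i$ have load at least $\eta_i$ when round $i$ starts. This holds for $i=0$. During round $i$, the loads in $U_i$ remain at least $\eta_i-2$, so these anchors receive no monitors. All other loads can only increase. Each member of $X$ was examined and was not moved. Hence every anchor that it meets has load at least $\eta_i-4=\eta_{i+1}$ at the end of the round, and the claim follows.

If round $i$ is reached, then $2^i\le s(U_i)\le N^2$. So $i\le2L$ and $\eta_i-1\ge H/2$. When $U_{i+1}$ is evicted, we have
$$|X|\ge\frac H2\cdot\frac{s(U_i)}2\ge\frac H8\,s(U_{i+1}).\tag{1}$$
Each monitored block has at most one dismissal, so part (3) follows from part (2).

For (4), at most $B_{\rm mon}+(H+1)S$ unassigned monitors are ever handled. Consider the potential
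$$\Psi=\sum_a s(a)\ell(a)^2 .$$
Assigning an unassigned monitor raises $\Psi$ by at most $2H+1$. A move in round $i$ changes it by at most $-2(\eta_i-1)+1+2(\eta_i-4)+1=-4$. Nothing else raises it. There are therefore $O(H(B_{\rm mon}+HS))$ moves.

The sizes $s(U_i)$ grow geometrically, so a call that ends in round $i$ takes $O(rH\,s(U_i))$ time. If it returns in line 2, it has made at least $s(U_i)/2$ moves, and we charge $O(rH)$ to each. Otherwise, by Equation (1), we can charge $O(r)$ to each dismissed monitor. ∎

### 3.5 Matching the active edges

Line 5 passes the net changes of the active edges to a separate structure, deletions first. The degrees in this structure never exceed $\Delta$. Lines 1–4 never read it.

**High-level idea.** The structure maintains the random greedy matching. Edges with very small priorities rarely change status, so they can afford to notify all their neighbors. The other matched edges notify only the edges that use them as witnesses.

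#### 3.5.1 Description of the greedy structure

Each edge receives a fresh uniform *priority* in $[0,1]$ when it enters the structure. It is *early* if its priority is at most $\tau=1/(\Delta L)$. Each vertex stores its incident edges and its matched edge.

An edge $x$ stores the number $c(x)$ of its vertices that lie in early matched edges of smaller priority. It may also have a *witness*, which is a matched edge of smaller priority that meets it. A matched edge lists the edges whose witness it is.

We use a priority queue without duplicates, implemented by [PT14]. It is filled by the following rules.

- An inserted edge computes its counter and is queued. A deleted edge leaves $M_{\rm gr}$ if it was matched, and is discarded.
- When an edge leaves $M_{\rm gr}$, the edges that used it as a witness lose their witness and are queued.
- When an early edge joins or leaves $M_{\rm gr}$, the edges of larger priority that meet it update their counters and are queued.

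We then repeatedly extract the queued edge $x$ of smallest priority. If $x$ is unmatched, has no witness, and has $c(x)=0$, we *inspect* it. That is, we find the matched edges that meet $x$, in $O(r)$ time. If one of them has smaller priority than $x$, the one of smallest priority becomes the witness of $x$. Otherwise they all leave $M_{\rm gr}$ and are queued, and $x$ joins $M_{\rm gr}$.

#### 3.5.2 Key properties

Every unmatched edge outside the queue has a witness or a positive counter. When the queue is empty, every unmatched edge therefore meets a matched edge of smaller priority. This characterizes the greedy matching, and proves Invariant 2.1(3).

Processing $x$ affects only $x$ and edges of larger priority. So when $x$ is extracted, all edges of smaller priority have their final status. It follows that, within one update, each edge is extracted at most once and changes status at most once.

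## 4 Update time analysis

Let $F$ be the number of activations in the phase. We have $F\le N^2$, and there are at most $N+F$ spells.

**Lemma 4.1.** $\mathbb ES\le3\,\mathbb EF/K$.

*Proof.* Each parking ends a different active period, so the terms $k/K$ contribute at most $F/K$. An activation of class $j$ contributes a term $b=4^j$ with conditional probability at most $p_j$, which is at most $1/K$ in expectation. Each promotion made for the degree bound parks at least $\Delta$ edges, so there are at most $F/\Delta$ such promotions. ∎

### 4.1 Evictions

The monitors influence which blocks turn out to be last, so $\mathbb EJ$ need not be $\mu$ times the expected number of spells. The next lemma limits this influence.

**Lemma 4.2.** *We have $\mathbb EJ\le4\mu(N+\mathbb EF)$ and $K\,\mathbb ES_{\rm ev}\le0.08\,(N+\mathbb EF)$.*

*Proof.* Condition on all tickets. A *record* is a finite sequence of pairs (step, edge). For a record $\rho$, consider the execution in which line 1 is replaced by the evictions listed in $\rho$, skipping pairs that do not name a current anchor. The spells and blocks of this execution do not depend on the monitoring coins.

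Let $\sigma_\rho$ be its number of spells, and let $J_\rho$ be the number of its last blocks whose coins succeed. Then $J_\rho$ is binomial, and
$$\mathbb E\,e^{J_\rho-2\mu\sigma_\rho}=(1+(e-1)\mu)^{\sigma_\rho}e^{-2\mu\sigma_\rho}\le1 .$$
Give a record of length $k$ the weight $(2N^2)^{-k}$. The weights sum to at most $2$.

The actual evictions form a record of length at most $S_{\rm ev}$, and this record reproduces the actual spells and blocks. Apply Lemma 2.1, use $\ln(2N^2)\le2L$, and average over the tickets. This gives
$$\mathbb EJ\le2\mu(N+\mathbb EF)+2L\,\mathbb ES_{\rm ev}+\ln2 .$$
By Lemma 3.1(3), $2LS_{\rm ev}\le0.04J$. Also $\ln2\le\mu N$. The first bound follows. The second follows from $KS_{\rm ev}\le8KJ/H=J/(50\mu)$. ∎

### 4.2 Activations

**Lemma 4.3.** $\mathbb EF=O(N)$.

View each lottery as a process in continuous time $\theta$, in which a ticket is revealed when $\theta$ reaches it. An activation of class $j$ is *running* while its edge is active and $\theta<p_j$. Given the past, each running activation is promoted at rate $1/(1-\theta)$. The activation *wins* if this happens, is *pre-empted* if its edge is parked while it is running, and *survives* otherwise.

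Call an activation *interrupted* if it is not the last activation of its edge, and its active period ends with the edge being parked at an anchor that is never evicted. Let $F_1$ count the interrupted activations that were pre-empted, and let $F_2$ count those that survived.

Consider an activation that is neither last nor interrupted. Its edge becomes, or is parked at, an anchor that is later evicted. An anchor $a$ accounts for at most $Ks(a)$ such activations. Hence
$$F\le N+KS_{\rm ev}+F_1+F_2.\tag{2}$$

The first claim uses the symmetry of a random order, in the spirit of the sample space analysis of [BB25].

**Claim 4.1.** $\mathbb EF_1\le N+K\,\mathbb ES_{\rm ev}$.

*Proof.* Let $x$ and $z$ be edges that meet and are activated in the same step. The probability that the promotion of $z$ pre-empts $x$ is
$$\mathbb E\int\mathbf 1[\text{both are running at }\theta]\,\frac{d\theta}{1-\theta},$$
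which is symmetric in $x$ and $z$. So the pre-emptions of an edge $x$ by an edge $z$ with $\mathrm{del}(z)<\mathrm{del}(x)$ have the same expected number as those with $\mathrm{del}(x)<\mathrm{del}(z)$.

Every activation counted by $F_1$ is of the first kind. An activation of the second kind is the last activation of $x$, unless the anchor $z$ is evicted. There are therefore at most $N+KS_{\rm ev}$ of the second kind. ∎

**Claim 4.2.** $\mathbb EF_2\le4K\,\mathbb ES_{\rm ev}+\mathbb EF/4+O(N)$.

*Proof.* Put $g_j=192\cdot8^j$. Let $G_j$ count the surviving interrupted activations of class $j$ that are followed by at least $g_j$ further interrupted activations of the same edge.

An edge with $F_x$ activations has at most
$$\sum_{j:\,16^j\le F_x}g_j\le220F_x^{3/4}\le F_x/8+O(1)$$
activations that are counted by $F_2$ and by no $G_j$. Thus
$$F_2\le\sum_jG_j+F/8+O(N).\tag{3}$$

Fix $j$. For the analysis only, *mark* each edge independently with probability $1/g_j$. Condition on the marks and on all tickets of the marked edges.

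*A bound for each fixed set.* Let $Z$ be a set of marked edges. An activation of $x$ in step $t$ is *$Z$-relevant* if it has class $j$, the edge $x$ is unmarked, and $x$ meets some $z\in Z$ with
$$t<\mathrm{del}(z)<\mathrm{del}(x).$$
The update sequence is fixed, so relevance is determined before the ticket is drawn.

Let $W_Z$ and $Y_Z$ be the numbers of $Z$-relevant activations that win and that survive, respectively. Let $I_Z$ be the integral, over all lotteries, of the total promotion rate of the running $Z$-relevant activations. As the lotteries proceed, $2^{-W_Z}e^{I_Z/2}$ is a martingale with initial value $1$: the expected loss from halving at a win cancels the growth of the second factor. Each survivor contributes at least $p_j$ to $I_Z$. Therefore
$$\mathbb E\exp(p_jY_Z/2-W_Z)\le1.\tag{4}$$

*Weights.* Write $j(i)$ for the class of the $i$-th activation of an edge, and define
$$\nu(z)=\frac1K+\sum_{i=1}^N8^{-j(i)}\,\mathbf 1[\pi(z,i)<p_{j(i)}],\qquad \nu_Z=\prod_{z\in Z}\nu(z).$$
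Under our conditioning these are constants, and $\ln\sum_Z\nu_Z\le\sum_{z\text{ marked}}\nu(z)$. Without the conditioning,
$$\mathbb E\,\nu(z)\le\frac1K+\frac1K\sum_{k\ge0}16^{k+1}8^{-k}4^{-k}=\frac{33}K .$$

*The actual set.* Let $Z^*$ consist of the marked edges that are anchors at the moment of their deletion. Every such anchor $z$ satisfies $\ln(1/\nu(z))\le s(z)$. Indeed, if $z$ won a lottery in class $k$, then $\nu(z)\ge8^{-k}$ and $s(z)\ge4^k\ge k\ln8$. Otherwise $\nu(z)\ge1/K$ and $s(z)\ge\Delta/K\ge\ln K$.

The marks are independent of the execution, so $\mathbb E\ln(1/\nu_{Z^*})\le\mathbb ES/g_j$. Applying Lemma 2.1 to Equation (4) and removing the conditioning, we get
$$\frac{p_j}2\,\mathbb EY_{Z^*}\le\mathbb EW_{Z^*}+\frac{\mathbb ES+33N/K}{g_j}.\tag{5}$$

Suppose that a $Z^*$-relevant activation of $x$ wins. Then $x$ meets an edge $z$ that is an anchor in the later step $\mathrm{del}(z)<\mathrm{del}(x)$. Anchors are disjoint, so $x$ has been evicted by then. Hence $W_{Z^*}\le e_j$, where $e_j$ is the number of evicted lottery winners of class $j$. Note that $\sum_j4^je_j\le S_{\rm ev}$.

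Next, fix the execution and consider an activation of $x$ in step $t$ that is counted by $G_j$. The later interrupted activations of $x$ provide $g_j$ distinct edges that meet $x$. Each of them is deleted as an anchor strictly between steps $t$ and $\mathrm{del}(x)$. The activation is $Z^*$-relevant if $x$ is unmarked and one of these edges is marked. This has probability at least $(1-1/192)(1-1/e)\ge1/2$. So $\mathbb EY_{Z^*}\ge\mathbb EG_j/2$.

Substituting both bounds in Equation (5) yields
$$\mathbb EG_j\le4K\,4^j\,\mathbb Ee_j+\frac{4\cdot4^j}{g_j}\,(K\,\mathbb ES+33N).$$
Since $\sum_j4^j/g_j=1/96$, Lemma 4.1 gives
$$\sum_j\mathbb EG_j\le4K\,\mathbb ES_{\rm ev}+\mathbb EF/8+2N.$$
The claim now follows from Equation (3). ∎

*Proof of Lemma 4.3.* By Equation (2), the two claims and Lemma 4.2,
$$\mathbb EF\le O(N)+6K\,\mathbb ES_{\rm ev}+\mathbb EF/4\le O(N)+0.73\,\mathbb EF .$$
As $\mathbb EF$ is finite, it is $O(N)$. ∎

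### 4.3 Scanning and balancing

The next lemma is deterministic. It shows that bounded loads at every step limit the number of snapshots that the monitors can use up.

**Lemma 4.4.** *There are at most $2HS$ complete monitored blocks.*

*Proof.* The *height* of a nonempty interval of steps is the largest $b$ such that the interval contains a multiple of $2^b$. Heights lie in $[0,L]$. Two adjacent disjoint intervals have different heights, because there is a multiple of $2^{b+1}$ between any two odd multiples of $2^b$.

For an anchor $a$, let $I(a)$ be the interval of steps in which $a$ is present immediately after line 1. If $I(a)$ is nonempty, let $h(a)$ be its height.

For each $b=0,\dots,h(a)$, the anchor makes two payments: one at the first multiple of $2^b$ in $I(a)$, and one at the last. In each, it pays $1/(h(a)-b+1)$ to every monitor assigned to it immediately after line 1 of that step. By Lemma 3.1(1), it pays at most $2H\lambda\,s(a)$ in total. It therefore suffices to show that every complete monitored block receives at least $\lambda$.

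Fix such a block, and let $x$ be its edge. Let $t_0<\dots<t_\Lambda$ be the steps of its scans, including the scan that ends it. For $0\le k<\Lambda$, let $C_k=(t_k,t_{k+1}]$, and let $h_k$ be the height of $C_k$. By Lemma 3.1(1) and (2), $x$ is assigned after line 1 of every step in $(t_0,t_\Lambda]$.

Suppose that $1\le k\le\Lambda-2$ and that $x$ is assigned to $a$ after line 1 of a step in $C_k$. We claim that
$$I(a)\subseteq C_{k-1}\cup C_k\cup C_{k+1}.\tag{6}$$
If $a$ had been created before step $t_{k-1}$, it would belong to the snapshot taken in that step, and so would be gone by step $t_k$. This gives the left end of (6). For the right end, note that $a$ was created before step $t_{k+1}$. It is either removed before the scan in that step or included in its snapshot, and in both cases it is gone by step $t_{k+2}$.

Put $\delta_k=\max\{h_k-h_{k-1},0\}$. For each $b$ with $h_{k-1}<b\le h_k$, let $t$ be the first multiple of $2^b$ in $C_k$, and let $a$ be the anchor to which $x$ is assigned in step $t$. By (6), $t$ is also the first multiple of $2^b$ in $I(a)$, and $h(a)\le h_k+\delta_{k+1}$. So the payments at first multiples that $x$ receives during $C_k$ total at least
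$$\sum_{i=1}^{\delta_k}\frac1{\delta_{k+1}+i}\ \ge\ \ln\frac{\delta_k+\delta_{k+1}+1}{\delta_{k+1}+1}\ \ge\ \frac12\ln\frac{\delta_k+1}{\delta_{k+1}+1}+\frac{\ln2}2\,\mathbf 1[\delta_k\ge1].$$
The last inequality is immediate when $\delta_k=0$. Otherwise it follows from $(u+v+1)^2\ge2(u+1)(v+1)$, which holds for $u\ge1$ and $v\ge0$.

The logarithms telescope when we sum over $k=1,\dots,\Lambda-2$. Payments at first multiples thus give the block at least
$$\frac{\ln2}2\,\big|\{1\le k\le\Lambda-2:\ h_k>h_{k-1}\}\big|-\frac12\ln(L+1).$$
Containment (6) is symmetric in time. Hence payments at last multiples give the same bound with the condition $h_k>h_{k+1}$.

For each $1\le k\le\Lambda-3$ we have $h_k\ne h_{k+1}$, so this pair contributes to one of the two counts. The block therefore receives at least
$$\frac{\ln2}2(\Lambda-3)-\ln(L+1)\ge2\lambda-\lambda=\lambda.\qquad∎$$

**Corollary 4.1.** *The expected number of scans in the phase is $O(N\log L)$. Lines 1–4 take $O(rN\log L)$ expected time in total.*

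*Proof.* Lemmas 4.1–4.3 give $\mathbb ES=O(N/L^3)$ and $\mathbb EJ=O(N/L^2)$. By Lemma 4.4,
$$\mathbb EB_{\rm mon}\le\mathbb EJ+2H\,\mathbb ES=O(N/L^2).$$
By Lemma 3.1(4), balancing takes $O(rN)$ expected time.

Let $B$ be the number of all blocks. The coin of a block is fresh when the block starts, so $\mathbb EB_{\rm mon}=\mu\,\mathbb EB$. Hence $\mathbb EB=O(N)$. There are at most $\Lambda B+F$ scans, and $\Lambda=O(\log L)$.

Each scan pays $O(r)$ for creating its snapshot and for all later work on that snapshot. Each activation pays $O(r)$ for its list operations, including a later parking or promotion and the undoing of either. Finally, the expected number of tickets below their thresholds is at most $\mathbb EF/K$, and sorting them costs $O(L)$ per ticket. ∎

### 4.4 Matching the active edges

A greedy matching is a greedy independent set in the line graph, and an edge update is a vertex update of that graph. We first analyze one such update.

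Let $G$ be a graph of maximum degree at most $d$, where $d\ge2$, and let $z$ be a vertex. Run the greedy algorithm on $G$ and on $G-z$ with the same uniform priorities. A vertex *rings* when time $\theta$ reaches its priority. It is *undecided* in a run if it belongs to that graph, has not rung, and has no selected neighbor. Its *eliminator* is the first selected vertex in its closed neighborhood.

Let $R_\theta$ be the set of vertices undecided in both runs, and let $D_\theta$ be the set of those undecided in exactly one. Initially $D_0=\{z\}$. A vertex *flips* if it is selected in exactly one run, which happens precisely when it rings while in $D$. Let $\varphi_\theta$ be the number of flips up to time $\theta$.

The sets evolve as follows. When a vertex of $R$ rings, it and all its neighbors leave $R\cup D$. When a vertex $u\in D$ rings, it leaves $D$, possibly with some of its neighbors in $D$. Its neighbors in $R$ move to $D$, and we call them the *children* of $u$. No vertex returns to a set that it has left.

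The bound $\mathbb E\varphi_1\le1$ in the next lemma is due to [CHK16]. A related martingale analysis of random greedy appears in [DMM24].

**Lemma 4.5.** *We have $\mathbb E[|D_\theta|+\varphi_\theta]\le1$ for all $\theta$, and $\mathbb E\varphi_\theta\le2\theta$ for $\theta\le1/2$. Moreover, $\mathbb E\varphi_1^2=O(d^2)$.*

*Proof.* Let $Y=|D|+\varphi$. All vertices of $R\cup D$ ring at the same rate $1/(1-\theta)$. A ring of $u\in D$ increases $Y$ by at most the number of neighbors of $u$ in $R$. A ring of $v\in R$ decreases $Y$ by the number of neighbors of $v$ in $D$. These amounts have equal sums, so $Y$ is a nonnegative supermartingale with initial value $1$.

It follows that $\mathbb E\varphi_\theta=\int_0^\theta\mathbb E|D_t|\,dt/(1-t)\le2\theta$ for $\theta\le1/2$.

Every jump of $Y$ has absolute value at most $d$. At most $1+d\varphi_1$ vertices ever enter $D$, so the absolute values of the jumps sum to at most $2(1+d\varphi_1)$. For a nonnegative supermartingale, the expected increase of the square is at most the expected sum of the squared jumps. Thus $\mathbb E\varphi_1^2\le1+2d(1+d)$. ∎

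The next lemma replaces the $O(\log n)$ bound of [BDH+19] by $O(\log d)$. The device of counting paths in one time window by using the randomness of the preceding window comes from Fischer and Noever [FN20].

**Lemma 4.6.** *The expected number of vertices whose eliminators differ in the two runs is $O(\log d)$.*

Call an induced path $(u_0,\dots,u_k)$ *open* at a given time if $u_0\in R\cup D$ and $u_1,\dots,u_k\in R$. Define $b_0=1$, and for $k\ge1$ define
$$b_k=k^{k/2}+(2k)^ke^{-k^{3/2}/2}.$$

**Claim 4.3.** *Fix a window $(\theta,\theta+T]$. Condition on the history up to $\theta$, and on the priorities of a set $P$ of vertices that ring in the window. For any vertex $u_0$, the expected number of open paths with $k$ edges starting at $u_0$ at time $\theta+T$ is at most $b_k/T^k$.*

*Proof.* Assume $k\ge1$. The vertices of $P$ are outside $R$ at the end of the window, so in this proof we replace $R$ by $R\setminus P$. We use the following fact.

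$(*)$ Let a vertex set $U$ be fixed at the start of a time interval of length $\sigma$. The probability that, at the end of the interval, $U\subseteq R\cup D$ and at least $m$ vertices of $R$ have a neighbor in $U$ is at most $e^{-m\sigma}$.

Indeed, $R$ only shrinks, so there must be at least $m$ such vertices throughout the interval. Each rings at rate at least $1$, and any such ring removes a vertex of $U$ from $R\cup D$.

Split the first half of the window into $k$ intervals of length $\sigma=T/(2k)$. Consider a path that is open at the start of one of them. By $(*)$, its expected number of open one-vertex extensions at the end of that interval is at most $\sum_{m\ge1}e^{-m\sigma}\le1/\sigma$. Every prefix of an open path was open at all earlier times. By induction, the expected number of open paths with $k$ edges from $u_0$ at the middle of the window is at most $(2k/T)^k$.

For a path that is open at the end of the window, let $c_i$ be the number of open one-vertex extensions of $(u_0,\dots,u_i)$ at that time, for $0\le i<k$. Open paths are induced, so these $k$ sets of extending vertices are disjoint. We distinguish two kinds of paths.

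- Suppose $\sum_ic_i\le k^{3/2}/T$. Then $\prod_ic_i\le(\sqrt k/T)^k$. Choosing successive extensions uniformly at random produces this path with probability $1/\prod_ic_i$. So there are at most $(\sqrt k/T)^k$ such paths.
- Suppose $\sum_ic_i>k^{3/2}/T$. By $(*)$, a given path that is open at the middle of the window ends up being of this kind with probability at most $e^{-k^{3/2}/2}$.

Adding the two contributions proves the claim. ∎

*Proof of Lemma 4.6.* A vertex that never enters $D$ has the same eliminator in both runs. The vertices that enter $D$ form a tree rooted at $z$ under the child relation. Let $P_\gamma$ be the expected number of vertices at depth $\gamma$.

While $u\in D$ has $m$ neighbors in $R$, it produces $m$ children at rate $1/(1-\theta)$. It is removed by the ring of a neighbor in $R$ at rate $m/(1-\theta)$. So, given the history when $u$ enters $D$, its expected number of children equals the probability of such a removal. Hence $P_\gamma\le1$ for all $\gamma$.

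We next prove a tail bound. Let $q=\lceil\log_2d\rceil$. Cut $(0,1]$ at the points $2^{-q},2^{-q+1},\dots,1/2$ into windows $0,\dots,q$. Their lengths satisfy $T_0\le1/d$ and $T_i\le2T_{i-1}$.

Consider a path $z=u_0,\dots,u_\gamma$ in the tree. It is induced in $G$, because $u_{i+1}$ remains in $R$ until $u_i$ rings. The vertices $u_0,\dots,u_{\gamma-1}$ ring in this order. Suppose $k_i$ of them ring in window $i$. Then the path splits into consecutive pieces with $k_0,\dots,k_q$ edges. If $k_i\ge1$, then piece $i$ is open at the start of window $i$, and its first $k_i$ vertices ring in that window in order.

Fix $k_0,\dots,k_q$, and count the sequences of pieces with these properties one window at a time. There are at most $d^{k_0}$ choices for piece $0$. Given the history up to the start of window $i$ and a choice of piece $i$, its vertices ring as required with probability at most $(2T_i)^{k_i}/k_i!$. Conditioned also on their priorities, Claim 4.3 bounds the expected number of choices for piece $i+1$ by $b_{k_{i+1}}/T_i^{k_{i+1}}$.

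Multiplying, the expected number of such paths is at most $\prod_ib_{k_i}4^{k_i}/k_i!$. Consequently,
$$\sum_\gamma2^\gamma P_\gamma\le\Big(\sum_{k\ge0}\frac{8^kb_k}{k!}\Big)^{q+1}=d^{O(1)},$$
where the series converges because $k!\ge(k/e)^k$. We conclude that
$$\sum_\gamma P_\gamma\le\sum_\gamma\min\{1,\,d^{O(1)}2^{-\gamma}\}=O(\log d).\qquad∎$$

**Lemma 4.7.** *Fix a sequence of $k$ updates to an initially empty hypergraph that always has at most $N$ edges and degree at most $\Delta$. The structure of Section 3.5 processes it in $O(kr\log L)$ expected time, and makes at most $k$ changes to $M_{\rm gr}$ in expectation.*

*Proof.* The bound on the changes follows from Lemma 4.5. We bound the three sources of work in turn.

*Inspections.* Define the *label* of an edge $x$, between updates, to be $\bot$ if $c(x)>0$, and to be its eliminator otherwise. After an update in which $x$ is inspected, its label is its witness or $x$ itself. That edge must leave $M_{\rm gr}$ before $x$ is inspected again, and this changes the label. So the number of inspections is at most $k$ plus the number of label changes.

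Consider one update. An early edge changes its label only if it flips. Let $V_1$ and $V_2$ be the sets of edges undecided at time $\tau$ in the runs before and after the update. An edge that is not early has label $\bot$ if it is outside $V_i$. If it is in $V_i$, its label is its eliminator in the greedy run on $V_i$. By Lemma 4.5, $\mathbb E|V_1\triangle V_2|\le1$.

We use the standard sparsification property of random greedy [BFS12]. By the argument for $(*)$, a given edge is undecided at time $\tau$ and has at least $d=3L/\tau$ undecided neighbors with probability at most $e^{-3L}$. So the line graphs of $V_1$ and $V_2$ both have degree at most $d=3L^8$, except with probability at most $2/N^2$. The exceptional event contributes $O(1)$ expected label changes.

Otherwise, condition on the history up to $\tau$. The remaining priorities are independent and uniform. Pass from $V_1$ to $V_1\cap V_2$ and then to $V_2$, one edge at a time, and apply Lemma 4.6 to each change. The expected number of label changes in the update is thus $O(\log d)=O(\log L)$. Inspections take $O(kr\log L)$ expected time in total.

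*Early edges.* By Lemma 4.5, at most $2\tau$ early edges flip per update in expectation. Each causes $O(r\Delta)$ counter and queue operations, of cost $O(L)$ each. This is $O(r)$ expected time per update.

*The queue.* Every other queue insertion is due to an inserted edge, a flip, or the loss of a witness that was set by an inspection. There are $O(k\log L)$ of these in expectation. If $r\ge L$, each costs $O(L)=O(r)$, and we are done.

If $r<L$, the line graph has degree at most $r\Delta\le L^7$. The number $X$ of edges queued in one update is at most $1+(L^7+1)\varphi_1$, so $\mathbb EX^2=O(L^{28})$ by Lemma 4.5. By [PT14], the queue operations of this update cost
$$O\big(X(1+\log_L(X+1))\big)=O\big(X+X^2/L^{28}\big).$$
Summed over all updates, this is $O(kr\log L)$ in expectation. ∎

### 4.5 Total runtime

We can now prove Theorem 1.1. Maximality follows from Invariant 2.1.

By Corollary 4.1, lines 1–4 take $O(rN\log L)$ expected time in a phase. Line 5 sends at most $2F$ updates to the greedy structure. These updates depend only on the input, the tickets and the monitoring coins, so they are independent of the priorities. We may therefore condition on them and apply Lemma 4.7. By Lemma 4.3, line 5 also takes $O(rN\log L)$ expected time.

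At most $F$ anchors are created, and $M_{\rm gr}$ changes at most $2\,\mathbb EF$ times in expectation. So the output changes $O(N)$ times per phase in expectation.

Every completed phase contains $N/4$ input updates. In an unfinished phase, $N=O(m_0+1)$, and $m_0$ is at most the number of earlier updates. The values of $N$ over all phases therefore sum to $O(1)$ times the number of updates. Finally, $N=O(n)$, so $\log L=O(\log\log n)$. This proves Theorem 1.1. Corollary 1.1 follows by maintaining the set of matched vertices, at cost $O(f)$ per change to the matching. ∎
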